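\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Ascr}{\mathcal{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fmod}{mod}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
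\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Topological, algebraic and Fourier-Mukai functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of positive characteristic. We show that every linear exact functor from $D^b(\coh(X))$ to the derived category of a smooth projective variety which lifts to stable $\infty$-categories is Fourier-Mukai if and only if $X$ is a point or a curve of genus $\le 1$. Every other $X$ is the source of a functor which lifts to stable $\infty$-categories but not to DG-categories over $\ZZ$, and of one which lifts to DG-categories over $\ZZ$ but is not Fourier-Mukai.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and varieties are connected. Exact functors between the triangulated categories $D^b(\coh(X))$ are assumed to be $k$-linear.

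By \cite[Theorem 8.15]{Toen}, an exact functor between the derived categories of two smooth projective varieties is Fourier-Mukai precisely when it lifts to the $k$-linear DG-enhancements. Rizzardo, Van den Bergh and Neeman \cite{RVN} found the first functor without such a lift. Raedschelders, Rizzardo and Van den Bergh \cite{RRV} produced one out of every variety of dimension $\ge3$ with a tilting bundle. Further examples are due to K\"ung \cite{Kung} and, with source $\PP^2$, to Canonaco and Ornaghi \cite{CO}.

Vologodsky \cite{Vologodsky} observed that in characteristic $p$ even a functor which has an enhancement may fail to be Fourier-Mukai. His examples are endofunctors of flag varieties which lift to DG-categories over $\ZZ$ but not over $\FF_p$. Borrowing the terminology of \cite{Schwede}, let us call an exact functor \emph{algebraic} if it lifts to DG-categories over $\ZZ$, and \emph{topological} if it lifts to stable $\infty$-categories (see Definition \ref{def:main}). Then
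\[
\text{Fourier-Mukai}\ \Longrightarrow\ \text{algebraic}\ \Longrightarrow\ \text{topological}.
\]
We decide, for every source variety, whether these implications can be reversed.

\begin{theorem}[see \S\ref{sec:proof}]\label{th:main}
For a smooth projective variety $X$ the following are equivalent. In \textup{(1)--(3)} the functors are $D^b(\coh(X))\to D^b(\coh(Y))$, where $Y$ runs over all smooth projective varieties.
\begin{enumerate}
\item Every topological functor is Fourier-Mukai.
\item Every algebraic functor is Fourier-Mukai.
\item Every topological functor is algebraic.
\item The additive category $\coh(X)$ has a flat lift to $\ZZ/p^2$ (Definition \ref{def:lift}).
\item $X$ is a point, $\PP^1$ or an elliptic curve.
\end{enumerate}
\end{theorem}

Thus both implications are strict for every variety of dimension $\ge2$ and every curve of genus $\ge2$, whatever the prime $p$. Neither a tilting bundle nor a lift of $X$ is needed. We do not know an earlier example of a topological, non-algebraic functor between derived categories of varieties. Ours has no lift which is linear over complex cobordism either (Remark \ref{rem:MU}).

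The theorem falls short of a description of all exact functors. It says nothing about functors without any enhancement, or about characteristic zero, and the targets $Y$ in our counterexamples are large.

The strategy of first constructing a functor to a non-geometric category, and then realizing that category geometrically, is taken from \cite{RRV}. We use their realization theorem, which builds on \cite{Orlov}. Our non-geometric target is a thickening of $X$ by a truncation of the dual Steenrod algebra. To tell $\ZZ$ from the sphere spectrum we use that $\HH^*(\FF_p/\ZZ)$ is a polynomial algebra while $\THH^*(\FF_p)$ is a divided power algebra. Dugger and Shipley \cite{DS} used the same fact to find topologically equivalent DG-algebras which are not quasi-isomorphic. What makes it visible on the triangulated level here is condition (4).

\section{Preliminaries on stable $\infty$-categories}\label{sec:prelims}
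Our reference for ring spectra is \cite{HA}. We write $\Sph$ for the sphere spectrum. Ordinary rings are regarded as ring spectra, ``commutative'' and ``associative'' mean $E_\infty$ and $E_1$, and tensor and fibre products are derived. The stable $\infty$-category of perfect complexes is denoted by $\Perf(-)$, mapping spectra by $\map(-,-)$, and passage to homotopy categories by $h$. If $X$ is a smooth projective variety then $h\Perf(X)=D^b(\coh(X))$.

\begin{definition}\label{def:main}
Let $E\to k$ be a map of commutative ring spectra. An \emph{$E$-linear lift} of an exact functor $F\colon D^b(\coh(X))\to D^b(\coh(Y))$ is an exact $E$-linear functor $f\colon\Perf(X)\to\Perf(Y)$ such that $F\cong hf$ as graded functors. We call $F$ \emph{topological}, \emph{algebraic} or \emph{Fourier-Mukai} if it has an $E$-linear lift for $E=\Sph$, $\ZZ$ or $k$ respectively.
\end{definition}

For an ordinary ring $E$, exact $E$-linear functors are the same as quasi-functors of DG-categories over $E$ \cite{Cohn}. So this agrees with the introduction and with \cite{RRV}.

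Since $k$ is perfect, there is no difference between working over $k$ and over $\FF_p$.

\begin{lemma}\label{lem:perfect}
\begin{enumerate}
\item The cotangent complex of $\FF_p\to k$, as a map of commutative ring spectra, vanishes.
\item If $B$ is a $k$-algebra and $M$ is a $k$-central bimodule, then $\HH^*_{\FF_p}(B,M)=\HH^*_k(B,M)$.
\item An exact functor with an $\FF_p$-linear lift is Fourier-Mukai.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Q=k\otimes_{\FF_p}k$. Higher Tor groups of perfect algebras over a perfect ring vanish \cite[Lemma 3.16]{BS}, so $k\otimes_Qk\simeq k$. Hence $L_{k/\FF_p}[1]\simeq L_{k/Q}=0$, which is (1). It also follows that restriction along $B\otimes_{\FF_p}B^\circ\to (B\otimes_{\FF_p}B^\circ)\otimes_Qk=B\otimes_kB^\circ$ is fully faithful on derived categories, which gives (2).

For (3), let $G,G'$ be generators of $\Perf(X),\Perf(Y)$, with derived endomorphism algebras $A,A'$. An $\FF_p$-linear lift $f$ is given by the $A\otimes_{\FF_p}A'^\circ$-module $M=\RHom(G',fG)$. The cohomology of $M$ is bounded, and $Q$ acts on it through $k$ because $hf$ is $k$-linear. Therefore $M\simeq M\otimes_Qk$ is the restriction of an $A\otimes_kA'^\circ$-module. This module defines a $k$-linear lift.
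\end{proof}

In $\FF_p$ the element $p$ has a null-homotopy, which is unique up to homotopy. Let $\gamma,\gamma'\colon\FF_p\to B$ be maps of associative ring spectra. The two resulting null-homotopies of $p$ in $B$ differ by an element
\[
\beta(\gamma,\gamma')\in\pi_1B .
\]
It is natural in $B$, and $\beta(\gamma,\gamma'')=\beta(\gamma,\gamma')+\beta(\gamma',\gamma'')$.

We put
\[
R=R_\infty=k\otimes_{\Sph}\FF_p,\qquad R_n=\tau_{\le n}R,
\]
and we write $\lambda\colon k\to R$ and $\rho\colon\FF_p\to R$ for the inclusions of the two factors. We have $\pi_*R=k\otimes_{\FF_p}\pi_*(\FF_p\otimes_\Sph\FF_p)$, and the second factor is the dual Steenrod algebra. So $\pi_0R=k$, the space $\pi_1R$ is one-dimensional, and every $\pi_iR$ is finite dimensional.

Each $R_n\to R_{n-1}$ is a square-zero extension \cite[Corollary 7.4.1.28]{HA}. By Lemma \ref{lem:perfect}(1), $\rho$ therefore extends to a map of commutative ring spectra
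\[
\rho\colon k\to R
\]
which is the identity on $\pi_0$. We keep the names $\lambda,\rho$ for the induced maps to $R_n$ and for their restrictions to $\FF_p$.

The image of $\beta(\rho,\lambda)$ under $R\to k\otimes_\ZZ\FF_p$ generates $\Tor_1^\ZZ(k,\FF_p)$, as one sees from the Koszul resolution of $\FF_p$. Hence
\begin{equation}\label{eq:R1}
\beta(\rho,\lambda)\ne0\qquad\text{and}\qquad R_1\simeq k\otimes_\ZZ\FF_p .
\end{equation}

\begin{lemma}\label{lem:nosection}
Let $n\ge2p$.
\begin{enumerate}
\item The map of associative ring spectra $R_n\to R_1$ has no section.
\item Regard $R_n$ as a $\ZZ$-algebra through $\rho$. If $\gamma\colon\FF_p\to R_n$ is a map of associative $\ZZ$-algebras, then $\beta(\gamma,\rho)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:R1}, $R_1$ is the DG-algebra $k[\epsilon]/(\epsilon^2)$ with $\epsilon$ in homological degree one. So $\Ext^*_{R_1}(k,k)$ is a polynomial ring on a class of degree two. A section would make the ring map $\Ext^*_{R_1}(k,k)\to\Ext^*_{R_n}(k,k)$ injective. It is thus enough to show that $x^p=0$ for all $x\in\Ext^2_{R_n}(k,k)$.

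The map $k\otimes_Rk\to k\otimes_{R_n}k$ is bijective on $\pi_i$ for $i\le n$. Dually, $\Ext^i_{R_n}(k,k)\to\Ext^i_R(k,k)$ is bijective for $i\le n$, so we may replace $R_n$ by $R$. B\"okstedt's theorem says that $\pi_*\THH(\FF_p)=\FF_p[\sigma]$ with $\sigma$ of degree two \cite[\S IV.4]{NS}. Therefore
\[
\pi_*(k\otimes_Rk)=k\otimes_{\FF_p}\pi_*\THH(\FF_p)=k[\sigma].
\]
The Yoneda product is dual to the coproduct $k\otimes_Rk\to k\otimes_Rk\otimes_Rk$. This coproduct is a ring map since $R$ is commutative, and $\sigma$ is primitive for degree reasons. Hence $x^p(\sigma^p)=p!\,x(\sigma)^p=0$, and so $x^p=0$.

(2) Regard $R_n$ as a $k$-algebra through $\rho$. Then $\gamma$ extends to a $k$-algebra map $k\otimes_\ZZ\FF_p\to R_n$, which sends a generator of $\pi_1$ to $\beta(\gamma,\rho)$. If this element were non-zero, the composition $k\otimes_\ZZ\FF_p\to R_n\to R_1$ would be an equivalence. This contradicts (1).
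\end{proof}

\section{Geometric realization of the universal topological functor}\label{sec:universal}
Let $X$ be a smooth projective variety. For $0\le n\le\infty$ consider the spectral scheme
\[
X_n=X\times_{\Spec k,\lambda}\Spec R_n
\]
and its projection $\lambda_n\colon X_n\to X$. \emph{We always regard $\Perf(X_n)$ as a $k$-linear category through $\rho$.} Then
\[
\lambda_n^*\colon\Perf(X)\to\Perf(X_n)
\]
is an exact functor of stable $\infty$-categories which comes with no linear structure. Nevertheless $h\lambda_n^*$ is $k$-linear, because $\pi_0\lambda=\pi_0\rho$. The projection formula gives
\begin{equation}\label{eq:homs}
\map(\lambda_n^*E,\lambda_n^*E')\simeq\RHom_X(E,E')\otimes_{k,\lambda}R_n .
\end{equation}

Two values of $n$ are special. By \eqref{eq:R1} we have $X_1=X\times_{\Spec\ZZ}\Spec\FF_p$, so $\lambda_1^*$ is $\ZZ$-linear. For $n=\infty$ we have $\Perf(X_\infty)=\Perf(X)\otimes_\Sph\Perf(\FF_p)$. So every exact functor $f\colon\Perf(X)\to\Perf(Y)$ factors as
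\begin{equation}\label{eq:universal}
f\simeq\bar f\circ\lambda_\infty^*,\qquad\text{with $\bar f\colon\Perf(X_\infty)\to\Perf(Y)$ linear over $\FF_p$.}
\end{equation}

We use the following result.

\begin{theorem}[{\cite[\S3]{RRV}}]\label{th:RRV}
Let $\mathsf B$ be a finite dimensional $A_\infty$-algebra with a finite decreasing filtration $\mathsf B=F^0\supset F^1\supset\cdots$ such that $m_r(F^{i_1}\otimes\cdots\otimes F^{i_r})\subset F^{i_1+\cdots+i_r}$. Assume that $\Perf(\mathsf B/F^1)$ is $k$-linearly equivalent to an admissible subcategory of the perfect complexes on a smooth projective variety. Then there is a fully faithful $k$-linear functor $\Perf(\mathsf B)\to\Perf(Y)$ with $Y$ smooth and projective.
\end{theorem}

\begin{proposition}\label{prop:realization}
For $n<\infty$ there are a smooth projective variety $Y$ and a fully faithful $k$-linear functor $j\colon\Perf(X_n)\to\Perf(Y)$.
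\end{proposition}
\begin{proof}
Let $G$ be a generator of $\Perf(X)$ and put $A=\RHom_X(G,G)$. Since $\lambda_n$ is affine, $\lambda_n^*G$ generates $\Perf(X_n)$. Its endomorphism algebra is $B=A\otimes_{k,\lambda}R_n$.

The Whitehead tower $\tau_{\ge*}$ is a lax symmetric monoidal functor from spectra to filtered spectra. So $\tau_{\ge*}R_n$ is a filtered commutative ring spectrum, and both $\lambda$ and $\rho$ make it a $k$-algebra. It follows that $F^*B=A\otimes_{k,\lambda}\tau_{\ge*}R_n$ is, through $\rho$, an associative algebra in filtered complexes over $k$. We have $F^0B=B$ and $F^{n+1}B=0$. The graded pieces $A\otimes_k\pi_iR[i]$ have finite dimensional cohomology, and the zeroth one is the $k$-algebra $A$.

It remains to choose a model. By the Rees construction, filtered complexes are complexes of weight graded $k[t]$-modules, with $t$ of weight $-1$. Represent $F^*B$ by a cofibrant weight graded DG-algebra over $k[t]$ \cite[Theorem 4.1.8.4]{HA}. Its underlying complex is homotopy equivalent to a finite free one with generators in weights $0,\dots,n$. The unit splits off, as one sees by composing $B\to B/F^1B=A$ with a linear retraction $A\to k$. Homotopy transfer over $k[t]$ thus puts a strictly unital $A_\infty$-structure on the finite free complex. Setting $t=1$ we obtain a filtered $A_\infty$-algebra $\mathsf B\simeq B$ as in Theorem \ref{th:RRV}, with $\mathsf B/F^1\simeq A$. Since $\Perf(A)\simeq\Perf(X)$, that theorem applies.
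\end{proof}

\section{Flat lifts of categories of sheaves}\label{sec:lifts}
\begin{definition}\label{def:lift}
A \emph{flat lift} of an $\FF_p$-linear category $\Ascr$ is a $\ZZ/p^2$-linear category $\widetilde\Ascr$ with the same objects, whose groups of morphisms are free $\ZZ/p^2$-modules, together with an identification $\widetilde\Ascr/p=\Ascr$.
\end{definition}
We denote the groups of morphisms in $\widetilde\Ascr$ by $\widetilde\Hom$. A flat lift of $\Ascr$ restricts to a flat lift of any full subcategory. Recall that a $\ZZ/p^2$-module is free if and only if the kernel of multiplication by $p$ equals its image.

\begin{proposition}\label{prop:lift}
Let $g\colon\Perf(X)\to\Perf(X_n)$ be an exact functor such that $hg$ and $h\lambda_n^*$ have isomorphic restrictions to $\coh(X)$. Assume that
\begin{enumerate}
\item[(a)] $n\ge1$ and $g$ is $k$-linear, or
\item[(b)] $n\ge2p$ and $g$ is $\ZZ$-linear.
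\end{enumerate}
Then $\coh(X)$ has a flat lift.
\end{proposition}
\begin{proof}
For $E\in\coh(X)$ choose an equivalence $\alpha_E\colon gE\simeq\lambda_n^*E$ representing the given natural isomorphism. Let $g_1$ be the composition of $g$ with restriction to $X_1$, and form the fibre product of stable $\infty$-categories
\[
\Perf(X)\times_{g_1,\Perf(X_1),\lambda_1^*}\Perf(X).
\]
Let $\widetilde\Ascr$ be the full subcategory of its homotopy category on the objects $(E,E,\alpha_E|_{X_1})$ with $E\in\coh(X)$. Thus $\widetilde\Hom(E,E')$ is $\pi_0$ of the spectrum
\begin{equation}\label{eq:pullback}
\map(E,E')\times_{\map(\lambda_1^*E,\lambda_1^*E')}\map(E,E'),
\end{equation}
where the first leg is $\alpha_{E'}\circ g_1(-)\circ\alpha_E^{-1}$ and the second is $\lambda_1^*$.

By naturality of $\alpha$ the two legs agree on $\pi_0$, and by \eqref{eq:homs} they are injective there. Since $E$ and $E'$ are sheaves, $\pi_1\map(E,E')=0$. Fix an identification $\pi_1R=k$. Then \eqref{eq:homs} gives $\pi_1\map(\lambda_1^*E,\lambda_1^*E')=\Hom(E,E')$. The long exact sequence of \eqref{eq:pullback} therefore reduces to
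\begin{equation}\label{eq:extension}
0\to\Hom(E,E')\xrightarrow{\ \partial\ }\widetilde\Hom(E,E')\to\Hom(E,E')\to0 .
\end{equation}
The map $\partial$ is compatible with composition on either side, where morphisms of $\widetilde\Ascr$ act on the left-hand term through their images in $\coh(X)$.

Write $p\cdot\id_E=\partial(b_E)$ with $b_E\in\End(E)$. If $\tilde u$ lifts $u\colon E\to E'$, then
\begin{equation}\label{eq:pu}
\partial(ub_E)=p\tilde u=\partial(b_{E'}u).
\end{equation}
So $(b_E)_E$ is an endomorphism of the identity functor of $\coh(X)$. Put $b=b_{\Oscr_X}\in k$. The natural transformation $b_E-b$ vanishes on $\Oscr_X$, hence on its subsheaves. Every coherent sheaf is a quotient of a finite sum of such subsheaves, so $b_E=b$ for all $E$.

Suppose that $b\ne0$. Then \eqref{eq:extension} and \eqref{eq:pu} show that the kernel and the image of $p$ on $\widetilde\Hom(E,E')$ are both equal to the image of $\partial$. So $\widetilde\Ascr$ is a flat lift, and it remains to compute $b$.

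Choose a closed point $x\in X$. The composition
\[
\Perf(\FF_p)\xrightarrow{-\otimes\Oscr_X}\Perf(X)\xrightarrow{\ g\ }\Perf(X_n)\xrightarrow{\ x^*\ }\Perf(R_n)
\]
sends $\FF_p$ to an object which $\alpha_{\Oscr_X}$ identifies with $R_n$. On endomorphisms it gives a map of associative ring spectra $\gamma\colon\FF_p\to R_n$. The same construction for $\lambda_n^*$ gives $\lambda$.

Now take $E=E'=\Oscr_X$ in \eqref{eq:pullback}. Each of the two components of $p\cdot\id$ has the null-homotopy coming from $\FF_p$. Hence $p\cdot\id$ is, up to sign, the boundary of the difference of their images in $\map(\lambda_1^*\Oscr_X,\lambda_1^*\Oscr_X)$. The functor $x^*$ identifies $\pi_1$ of this spectrum with $\pi_1R_1=\pi_1R_n$. Therefore
\[
\pm b=\beta(\gamma,\lambda)=\beta(\gamma,\rho)+\beta(\rho,\lambda).
\]
In case (a), $\gamma$ is a map of $\FF_p$-algebras, so $\gamma\simeq\rho$. In case (b), it is a map of $\ZZ$-algebras and Lemma \ref{lem:nosection}(2) applies. In both cases $\beta(\gamma,\rho)=0$, and $b\ne0$ by \eqref{eq:R1}.
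\end{proof}

Flat lifts rarely exist. The reason is the classical fact, going back to von Staudt, that the incidences in a projective plane over $\FF_p$ encode the equation $p=0$. See \cite{AZ} for its use in constructing non-liftable varieties. We need the following additive version.

\begin{lemma}\label{lem:staudt}
Let $V=k^3$ and let $\widetilde V$ be a free $\ZZ/p^2$-module with $\widetilde V/p=V$. It is not possible to assign to each subspace $U\subset V$ a free submodule $\widetilde U\subset\widetilde V$ with $\widetilde U/p=U$ in such a way that inclusions are preserved.
\end{lemma}
\begin{proof}
Suppose it is. Then $\widetilde U+\widetilde U'\subset(U+U')^\sim$, and equality holds by Nakayama's lemma. The sequence
\[
0\to\widetilde U\cap\widetilde U'\to\widetilde U\oplus\widetilde U'\to(U+U')^\sim\to0
\]
splits. So $\widetilde U\cap\widetilde U'$ is free with reduction $U\cap U'$, and hence equals its submodule $(U\cap U')^\sim$. Thus the assignment preserves sums and intersections.

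In particular $\widetilde V$ is the direct sum of the lifts of the three coordinate axes. The lifts of the lines $\langle1,0,1\rangle$ and $\langle0,1,1\rangle$ are graphs of isomorphisms between these summands. We use them to write $\widetilde V=N^3$, with $N$ a non-zero free $\ZZ/p^2$-module. Call $(a,b,c)\in\ZZ^3$ \emph{good} if the lift of the line $\langle a,b,c\rangle$ is $\{(av,bv,cv)\mid v\in N\}$. The three unit vectors, $(1,0,1)$ and $(0,1,1)$ are good. The identities
\begin{align*}
\langle1,-1,0\rangle&=(\langle1,0,1\rangle+\langle0,1,1\rangle)\cap(\langle1,0,0\rangle+\langle0,1,0\rangle),\\
\langle1,-1,m\rangle&=(\langle1,0,m\rangle+\langle0,1,0\rangle)\cap(\langle1,-1,0\rangle+\langle0,0,1\rangle),\\
\langle1,0,m+1\rangle&=(\langle1,-1,m\rangle+\langle0,1,1\rangle)\cap(\langle1,0,0\rangle+\langle0,0,1\rangle)
\end{align*}
hold in $V$, and also for the corresponding subgroups of $N^3$. By induction $(1,0,m)$ is good for all $m\ge0$. But $\langle1,0,p\rangle=\langle1,0,0\rangle$ in $V$. So $pN=0$, a contradiction.
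\end{proof}

\begin{lemma}\label{lem:C}
Let $C=k[s,t]/(s,t)^3$. The category $\fmod(C)$ of finite dimensional $C$-modules has no flat lift.
\end{lemma}
\begin{proof}
Assume that it has one. Put $V=(s,t)^2\subset C=\End(C)$. This space has dimension three, and each subspace $U\subset V$ is an ideal. Choose a lift $\tilde q_U$ of the projection $q_U\colon C\to C/U$ and put
\[
\widetilde U=\ker\bigl(\tilde q_U\circ-\colon\widetilde\Hom(C,C)\to\widetilde\Hom(C,C/U)\bigr).
\]
The map in question is surjective modulo $p$, hence split surjective. So $\widetilde U$ is free with reduction $U$.

Every morphism $C\to C/U$ has the form $cq_U$ with $c\in\End(C/U)$. So any other lift of $q_U$ has the form $(1+p\tilde c)\tilde q_U$, and $\widetilde U$ does not depend on the choice of lift. If $U\subset U'$ then $q_{U'}=rq_U$ for some $r$, and we may take $\tilde q_{U'}=\tilde r\tilde q_U$. Hence $\widetilde U\subset\widetilde U'$. This contradicts Lemma \ref{lem:staudt}.
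\end{proof}

\begin{proposition}\label{prop:wild}
If $\dim X\ge2$, or if $X$ is a curve of genus $g\ge2$, then $\coh(X)$ has no flat lift.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:C} it suffices to find $\fmod(C)$ as a full subcategory of $\coh(X)$. If $\dim X\ge2$ we use a closed immersion $\Spec C\to X$.

For curves we use Ringel's method of orthogonal bricks \cite{Ringel}. Let $S_0$ be a non-split extension of $\Oscr_X(x)$ by $\Oscr_X$, where $x$ is a point. It is a stable bundle of rank two and degree one. Put $S_1=S_0\otimes L$, where $L$ has degree zero and $L^{2}\not\cong\Oscr_X$. Then $\End(S_i)=k$ and $\Hom(S_0,S_1)=\Hom(S_1,S_0)=0$. By Riemann-Roch, $\Ext^1(S_1,S_0)$ has dimension $4(g-1)$, so it contains linearly independent elements $\xi_0,\xi_1,\xi_2$.

For $M\in\fmod(C)$ let
\[
0\to M\otimes_kS_0\to E_M\to M\otimes_kS_1\to0
\]
be the extension with class $1\otimes\xi_0+s\otimes\xi_1+t\otimes\xi_2$. Since $\Hom(S_0,S_1)=0$, a morphism $E_M\to E_{M'}$ induces linear maps $u_0,u_1\colon M\to M'$ on the outer terms. Since $\Hom(S_1,S_0)=0$, it is determined by them. A pair $(u_0,u_1)$ occurs if and only if it is compatible with the extension classes. This means that $u_0=u_1$ and that this map commutes with $s$ and $t$. So $\Hom(E_M,E_{M'})=\Hom_C(M,M')$.
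\end{proof}

\section{Curves of genus at most one}\label{sec:tame}
In this section $X$ is $\PP^1$ or an elliptic curve. We show that $h\lambda_\infty^*$ has an $\FF_p$-linear lift. Let $W$ be the ring of Witt vectors of $k$. Let $\widetilde X$ be $\PP^1_W$, respectively an elliptic curve over $W$ lifting $X$, and let $i\colon X\to\widetilde X$ be the inclusion.

\begin{lemma}\label{lem:tame}
One can choose, for each indecomposable $E\in\coh(X)$, an object $\widetilde E\in\Perf(\widetilde X)$ and an isomorphism $i^*\widetilde E\cong E$, in such a way that all the maps $\Ext^j(\widetilde E,\widetilde E')\to\Ext^j(E,E')$ are surjective.
\end{lemma}
\begin{proof}
For any choice of lifts, $\RHom(\widetilde E,\widetilde E')$ is a perfect complex over $W$ with reduction $\RHom(E,E')$. Its minimal model thus lives in degrees $0$ and $1$. So surjectivity is automatic for $j\ne0$. It is also automatic for $j=0$, unless $\Hom(E,E')$ and $\Ext^1(E,E')$ are both non-zero.

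Lift each closed point $x$ to a section $\tilde x$ of $\widetilde X$, and lift $\Oscr_{mx}$ to $\Oscr_{m\tilde x}\cong W[z]/(z^m)$. All morphisms between indecomposable torsion sheaves then lift. For $\PP^1$ we lift $\Oscr(m)$ to $\Oscr(m)$. This finishes that case, since $\Hom$ and $\Ext^1$ can both be non-zero only for two torsion sheaves.

On an elliptic curve indecomposable sheaves are semistable, and $\Ext^1(E,E')$ is dual to $\Hom(E',E)$. So we need only consider $E$ and $E'$ of the same slope $\mu\in\mathbb Q\cup\{\infty\}$. There is an autoequivalence $\Phi_\mu$ of $D^b(\coh(X))$ which identifies the torsion sheaves with the semistable sheaves of slope $\mu$ \cite[Chapter 14]{Polishchuk}. It is a composition of shifts, of twists by multiples of the origin, and of the transforms given by the Poincar\'e bundle and its dual. All these kernels lift to $W$. So there is a functor $\widetilde\Phi_\mu$ with $i^*\widetilde\Phi_\mu\cong\Phi_\mu i^*$, and we lift $\Phi_\mu(\Oscr_{mx})$ to $\widetilde\Phi_\mu(\Oscr_{m\tilde x})$.
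\end{proof}

Since $X=\widetilde X\times_{\Spec\ZZ}\Spec\FF_p$, we have
\[
X_1=\widetilde X\times_{\Spec\ZZ}\Spec(\FF_p\otimes_\ZZ\FF_p).
\]
The two copies of $\FF_p$ give two projections $\lambda_1,\rho_1\colon X_1\to X$ with $i\lambda_1\simeq i\rho_1$. Both restrict to the identity on $X_0=X$. The functor $\rho_1^*$ is $\FF_p$-linear.

\begin{lemma}\label{lem:rho}
There is an $\FF_p$-linear functor $\rho_\infty^*\colon\Perf(X)\to\Perf(X_\infty)$ which preserves connective objects and whose restriction to $X_1$ is $\rho_1^*$.
\end{lemma}
\begin{proof}
Let $V\subset U$ be affine open subsets of $X$. For $n\ge1$ let $L_n(U,V)$ be the space of lifts of $\rho_1\colon\Oscr_X(U)\to\Oscr_{X_1}(V)$ to a map of associative $\FF_p$-algebras $\Oscr_X(U)\to\Oscr_{X_n}(V)$. We claim that $L_\infty(U,V)$ is non-empty and connected.

Put $B=\Oscr_X(U)$ and $\Omega=\ker(B\otimes_{\FF_p}B\to B)$. The bimodule $\Omega$ is the cotangent complex of $B$ as an associative $\FF_p$-algebra \cite[Theorem 7.3.5.1]{HA}. For $n\ge2$, $\Oscr_{X_n}(V)$ is a square-zero extension of $\Oscr_{X_{n-1}}(V)$ by $M[n]$, where $M=\Oscr_X(V)\otimes_k\pi_nR$ is a central $B$-bimodule. So the obstruction to lifting a point of $L_{n-1}(U,V)$ lies in $\Ext^{n+1}(\Omega,M)$. If it vanishes, then $\pi_0$ and $\pi_1$ of the space of lifts are $\Ext^n(\Omega,M)$ and $\Ext^{n-1}(\Omega,M)$. For $r\ge1$, Lemma \ref{lem:perfect}(2) gives
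\[
\Ext^r(\Omega,M)=\HH^{r+1}_{\FF_p}(B,M)=\HH^{r+1}_k(B,M)=0,
\]
since $U$ is a smooth affine curve. By induction all $L_n(U,V)$ with $n<\infty$ are non-empty and simply connected. Hence their limit $L_\infty(U,V)$ is non-empty and connected.

Write $X=U_1\cup U_2$ with $U_1,U_2$ affine and put $U_{12}=U_1\cap U_2$. By the claim, the space
\[
L_\infty(U_1,U_1)\times_{L_\infty(U_1,U_{12})}L_\infty(U_{12},U_{12})\times_{L_\infty(U_2,U_{12})}L_\infty(U_2,U_2)
\]
is non-empty. A point of it is a map, lifting $\rho_1$, from the diagram of associative $\FF_p$-algebras $\Oscr_X(U_1)\to\Oscr_X(U_{12})\leftarrow\Oscr_X(U_2)$ to the corresponding diagram for $X_\infty$. By Zariski descent, $\Perf(X)$ and $\Perf(X_\infty)$ are the fibre products of the categories of perfect modules over these diagrams. We define $\rho_\infty^*$ by extension of scalars.
\end{proof}

\begin{proposition}\label{prop:tame}
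We have $h\lambda_\infty^*\cong h\rho_\infty^*$ as graded functors.
\end{proposition}
\begin{proof}
For an indecomposable sheaf $E$, the lift chosen in Lemma \ref{lem:tame} gives an isomorphism
\[
\alpha_E\colon\lambda_1^*E\cong\lambda_1^*i^*\widetilde E\cong\rho_1^*i^*\widetilde E\cong\rho_1^*E .
\]
These isomorphisms are natural for all morphisms $E\to E'[j]$, because all such morphisms lift to $\widetilde X$.

For sheaves $E,E'$ consider the restriction map
\[
\map(\lambda_\infty^*E,\rho_\infty^*E')\to\map(\lambda_1^*E,\rho_1^*E').
\]
Its fibre is $\RHom_X(E,N)$, where $N=\lambda_{\infty*}(\rho_\infty^*E'\otimes\tau_{\ge2}\Oscr_{X_\infty})$. The quasi-coherent complex $N$ lives in cohomological degrees $\le-2$. Since $X$ is a smooth curve, $\RHom_X(E,N)$ lives in degrees $\le-1$. Therefore
\begin{equation}\label{eq:bijective}
\Ext^j(\lambda_\infty^*E,\rho_\infty^*E')\xrightarrow{\ \cong\ }\Ext^j(\lambda_1^*E,\rho_1^*E')\qquad\text{for $j\ge0$.}
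\end{equation}
So $\alpha_E$ lifts uniquely to a morphism $\lambda_\infty^*E\to\rho_\infty^*E$. Its cone is perfect and vanishes on $X_0$, so it is zero by Nakayama's lemma. By injectivity of \eqref{eq:bijective}, the lifted isomorphisms are still natural for all morphisms $E\to E'[j]$.

Every object of $D^b(\coh(X))$ is a finite direct sum of shifts of indecomposable sheaves. So these isomorphisms extend to an isomorphism of graded functors.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{th:main}]
It is clear that (1) implies (2) and (3).

For $n<\infty$ let $j\colon\Perf(X_n)\to\Perf(Y)$ be as in Proposition \ref{prop:realization}, and put
\begin{equation}\label{eq:Fn}
F_n=h(j\lambda_n^*)\colon D^b(\coh(X))\to D^b(\coh(Y)).
\end{equation}
This is a $k$-linear exact functor. It is topological by construction, and $F_1$ is algebraic since $\lambda_1^*$ is $\ZZ$-linear. An $E$-linear lift of $F_n$ takes values in the essential image of $j$. As $j$ is $k$-linear and fully faithful, such a lift yields an $E$-linear functor $g\colon\Perf(X)\to\Perf(X_n)$ with $hg\cong h\lambda_n^*$.

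$(2)\Rightarrow(4)$. By assumption $F_1$ has a $k$-linear lift. Apply Proposition \ref{prop:lift}(a).

$(3)\Rightarrow(4)$. By assumption $F_{2p}$ has a $\ZZ$-linear lift. Apply Proposition \ref{prop:lift}(b).

$(4)\Rightarrow(5)$. This is Proposition \ref{prop:wild}.

$(5)\Rightarrow(1)$. If $X$ is a point, then every exact functor $F$ is isomorphic to $-\otimes_kF(k)$. Otherwise let $F\cong hf$ be topological, and write $f\simeq\bar f\lambda_\infty^*$ as in \eqref{eq:universal}. By Proposition \ref{prop:tame}, $\bar f\rho_\infty^*$ is an $\FF_p$-linear lift of $F$. So $F$ is Fourier-Mukai by Lemma \ref{lem:perfect}(3).
\end{proof}

\begin{remark}
Suppose that $X$ does not satisfy (5). Proposition \ref{prop:lift} involves only sheaves. So already the restriction of $F_{2p}$ to $\coh(X)$ is not isomorphic to the restriction of an algebraic functor. In particular $F_{2p}$ cannot be made algebraic by changing the way it commutes with the shift. The same holds for $F_1$ and Fourier-Mukai functors.
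\end{remark}

\begin{remark}\label{rem:MU}
Let $E$ be a connective commutative ring spectrum with $\pi_0E=\ZZ$ such that $E\to E/p$ is the unit of an associative $E$-algebra. By \cite{Angeltveit} this holds for complex cobordism and for connective complex K-theory. If $X$ does not satisfy (5), then $F_{2p}$ has no $E$-linear lift.

Indeed, $\ZZ$-linearity entered the proof of $(3)\Rightarrow(4)$ only through Lemma \ref{lem:nosection}(2), and that statement remains true over $E$. Given an $E$-algebra map $\gamma\colon\FF_p\to R_n$, compose it with the truncation $E/p\to\FF_p$ and extend scalars. This gives a $k$-algebra map $k\otimes_EE/p\to R_n$. Its source has homotopy $k$ in degrees $0$ and $1$ only, and a generator of $\pi_1$ is sent to $\beta(\gamma,\rho)$. We conclude from Lemma \ref{lem:nosection}(1) as before.
\end{remark}

\end{document}
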